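\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round,authoryear]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\DSBS}{\mathsf{DSBS}}
\newcommand{\SBES}{\mathsf{SBES}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\Val}{\mathsf{Val}}
\newcommand{\dev}{\mathsf{dev}}
\newcommand{\Prog}{\mathsf{Prog}}
\newcommand{\Rem}{\mathsf{Rem}}
\newcommand{\Cost}{\mathsf{Cost}}
\newcommand{\Free}{\mathsf{Free}}
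\newcommand{\Tail}{\mathsf{Tail}}
\allowdisplaybreaks

\title{Is Majority Optimal?\\ The Undecidability of Correlation Distillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In non-interactive correlation distillation, two players turn i.i.d.\ samples of a source $P$ into two fair bits that are as correlated as possible. The optimal correlation $\rho^\star(P)$ can be approximated to any accuracy. The best-known theorems and conjectures about its exact value say that Dictator, or Majority, is optimal for some particular source.

We show that no algorithm settles such statements in general. It is undecidable whether Majority is optimal for a given finite source, and whether one sample is as good as arbitrarily many. For every fixed rational $r\in(0,1)$, both $\rho^\star(P)\le r$ and $\rho^\star(P)\ge r$ are undecidable. The proofs determine $\rho^\star$ exactly for a family of sources, where it is a generating function for the solutions of an instance of Post's correspondence problem.
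\end{abstract}

\section{Introduction}

A \emph{source} is a distribution $P$ on a finite set $\cX\times\cY$. In \emph{Non-Interactive Correlation Distillation (NICD)}, Alice holds $x$ and Bob holds $y$, where $(x,y)\sim P^{\otimes n}$, and they try to agree on a fair bit without communicating. Let $\rho^\star_n(P)$ be the maximum of $\Ex[f(x)g(y)]$ over $[-1,1]$-valued $f,g$ of mean zero, and let $\rho^\star(P):=\sup_n\rho_n^\star(P)$.

The \emph{maximal correlation} $\rho(P)$ is the maximum of $\Ex[f(x)g(y)]$ over real functions of one sample with mean $0$ and variance $1$. It is a singular value, so it is easy to compute. \citet{Wit75} proved that
\begin{equation}\label{eq:wit}
\tfrac2\pi\arcsin\rho(P)\ \le\ \rho^\star(P)\ \le\ \rho(P).
\end{equation}
Attempts to locate $\rho^\star(P)$ in this interval have centered on two protocols.

\subsection{The Dictator Protocol}

In a Dictator protocol, both players look only at their first sample. This is optimal for the doubly symmetric binary source $\DSBS_r$, a pair of fair signs with correlation $r$. \citet{Yang07} asked about the erasure source $\SBES_p$, in which Alice holds a fair sign and Bob sees it with probability $p$. \citet{OW12} proved that a Dictator is optimal there for $p\ge1/2$.

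\subsection{The Majority Protocol}

The lower bound in \eqref{eq:wit} comes from a weighted vote. Each player applies the function that attains $\rho(P)$ to every sample and outputs the sign of the sum, and $n\to\infty$. For $\SBES_p$ with $p<1/2$, Majority was conjectured to be optimal for each odd $n$. \citet{IX25} refuted this. \citet{KKM26} found, nearly exactly, the range of $p$ in which it fails. They then conjectured that Majority is optimal in the limit, so that the lower bound in \eqref{eq:wit} is tight for these sources.

\subsection{Our Contributions}

One would like a criterion that says, for any source, whether one of these protocols is optimal. We prove that there is no computable criterion.

\paragraph{Can one tell when Majority is optimal?}
No. Tightness of the lower bound in \eqref{eq:wit} is undecidable (Theorem~\ref{thm:maj}). So is the optimality of Dictator (Theorem~\ref{thm:dict}).

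\paragraph{Can one determine the optimal correlation?}
Not exactly. Comparing $\rho^\star(P)$ with any fixed rational in $(0,1)$ is undecidable, in either direction (Theorem~\ref{thm:formula}). This holds although the source is finite and memoryless, each player outputs one bit, and the only constraint is that the bits are fair.

\subsection{Related Work \& Discussion}

\paragraph{Approximation.}
\citet{GKS16} showed that $\rho^\star(P)$ can be computed to any additive accuracy. They did so by solving the gap version of non-interactive simulation \citep{KA16} for binary targets. Larger targets were handled by \citet{DMN18} and \citet{GKR18}, and \citet{Wang26} gave polynomial sample bounds. Theorem~\ref{thm:formula} shows that the gap is necessary even for the single target $\DSBS_{1/2}$.

\paragraph{Techniques.}
Encoding a computation in the digits of an expectation goes back to probabilistic automata \citep{Paz71}. It underlies undecidability results for hidden Markov models \citep{Kiefer18} and for channels with memory \citep{EP18}. In those problems the automaton is part of the input. Here the players may use any functions, and the main work is to prove that simulating an automaton is their best option. Infinite decision lists are known to be extremal in other problems on product spaces. They are the limits of the lexicographic sets of \citet{Harper64}; see \citet{KD26} for recent examples. We also use a weak form of the theorem of \citet{FKN02}, and the characteristic-function method for Khintchine inequalities of \citet{Haa81}.

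\paragraph{What remains open.}
Our theorems concern families of sources. They do not settle the conjecture of \citet{KKM26} for $\SBES_p$, or the refined ``Majority is Least Stable'' conjecture discussed there. Our alphabets grow with the instance, and we do not know whether the problems stay undecidable for alphabets of bounded size.

\section{Optimality Problems and Standard Tools}

We say that \emph{Majority is optimal} for $P$ if $\rho^\star(P)=\frac2\pi\arcsin\rho(P)$, and that \emph{Dictator is optimal} if $\rho^\star(P)=\rho_1^\star(P)$. A source is \emph{rational} if its probabilities are rational. We write $\Ex[X;\cE]$ for $\Ex[X\mathbf 1_\cE]$, and set $\sign(0)=1$.

\paragraph{Post's problem.}
An instance consists of $N$ pairs of nonempty binary words, called tiles, each with a top word and a bottom word. A \emph{solution} is a nonempty sequence of tiles, with repetitions allowed, whose top and bottom concatenations are equal. The existence of a solution is undecidable \citep{Post46}. Let $N_k$ be the number of solutions with $k$ tiles.

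\paragraph{Orthogonal decomposition.}
Let $(x_i,y_i)$ be independent pairs with maximal correlations $\rho_i$. The Efron--Stein decompositions $F=\sum_TF^{=T}$ and $G=\sum_TG^{=T}$ of $F(x)$ and $G(y)$ satisfy
\begin{equation}\label{eq:ES}
\Ex[FG]=\sum_T\Ex[F^{=T}G^{=T}],\qquad
\big|\Ex[F^{=T}G^{=T}]\big|\le\|F^{=T}\|_2\|G^{=T}\|_2\prod_{i\in T}\rho_i
\end{equation}
\citep[Section 2]{Mos10}. In particular, $\rho(P\otimes W)=\max\{\rho(P),\rho(W)\}$. If $x'$ is obtained from $x$ by resampling each coordinate with probability $1/2$, then $\Ex[F(x)F(x')]=\sum_T2^{-|T|}\|F^{=T}\|_2^2$.

\paragraph{Berry--Esseen.}
If the $X_i$ are independent and centered, with total variance $1$, then the distribution function of $\sum_iX_i$ is within $6\sum_i\Ex|X_i|^3$ of the standard normal one \citep[Section XVI.5]{Fel71}.

\section{Our Results}

Our first two results concern the two protocols.

\begin{theorem}\label{thm:maj}
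There is a fixed source $W$ on $3\times3$ letters, with algebraic probabilities, for which the following problem is undecidable: given a rational source $P$, is Majority optimal for $P\otimes W$?
\end{theorem}

\begin{theorem}\label{thm:dict}
It is undecidable whether Dictator is optimal for a given rational source. This remains true under the promise that either $\rho_1^\star=\rho^\star$, or $\rho_n^\star<\rho^\star$ for every $n$.
\end{theorem}

When Majority is not optimal, a better finite protocol certifies this. Hence, for any sound and recursively axiomatized theory, there is a source for which Majority is optimal but the theory does not prove it. Both theorems build on an exact formula.

\begin{theorem}\label{thm:formula}
Fix a rational $r\in(0,1)$. Given an instance of Post's problem and a sign $\chi$, one can compute in polynomial time a rational source $P$ and rationals $K_0,\theta>0$ with
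\[
\rho^\star(P)=r+\chi K_0\sum_{k\ge1}N_k\theta^k .
\]
Consequently, ``$\rho^\star(P)\le r$'' and ``$\rho^\star(P)\ge r$'' are both undecidable for rational sources.
\end{theorem}

Our upper bounds never use $\Ex g=0$. So the results also hold in the formulation of \citet{KKM26}, where only Alice's bit must be fair.

\section{How does a source compute? (Proof of Theorems \ref{thm:maj}--\ref{thm:formula})}\label{sec:construction}

Our source is a slightly perturbed $\DSBS$. Occasionally Alice sees a blank, which tells her nothing about Bob's sign. Her bit must remain fair, so the best she can do is to move on to the next sample. This forces a protocol of unbounded depth. Much rarer letters give her small biases. These add up like digits, and her accumulated bias is the state of an automaton.

\subsection{Programs}

A \emph{program} $\cA$ consists of:
\begin{itemize}
\item a finite alphabet $\Sigma$ containing a letter $\#$, and states $0,1,\dots,Q$;
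\item a set $\cT$ of transitions $(q,B,q')$, with $q'\neq0$ and a label $B\subseteq\Sigma$ of size $1$ or $2$;
\item a set of nonzero accepting states $q$, each with a type $j(q)\in\{-1,0,1\}$.
\end{itemize}
At least one transition leaves state $0$. All such transitions have label $\{\#\}$, and no other label contains $\#$. A \emph{run} $\alpha$ is a path of $k\ge1$ transitions starting at $0$, and $B(\alpha)\subseteq\Sigma^k$ is the product of its labels. A run is accepting if its last state is, and it then has the type of that state.

For each $k$, the program defines the objective
\[
\val_k(\phi,\psi):=\sum_{\text{accepting runs $\alpha$ of length }k}\ \phi_\alpha\Ex_{\beta\in B(\alpha)}\psi_\beta .
\]
If $\alpha$ has type $j\ne0$, then $\phi_\alpha$ is fixed to be $j$. The other $\phi_\alpha$, and all $\psi_\beta$ for $\beta\in\Sigma^k$, range over $[-1,1]$. Let $\opt_k\in[0,|\cT|^k]$ be the maximum, and let $(\phi^*,\psi^*)$ be a $\pm1$-valued maximizer.

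The program is \emph{determined} if, for every $k$, all $\pm1$-valued maximizers have the same $\phi$. In that case,
\begin{equation}\label{eq:margin}
\opt_k-\val_k(\phi,\psi)\ \ge\ 2^{-k-1}\max_\alpha|\phi_\alpha-\phi^*_\alpha| .
\end{equation}
To see this, round all variables independently to $\pm1$, preserving their means. The objective is multilinear, and its values at sign vectors are multiples of $2^{-k}$. So the left side is at least $2^{-k}$ times the probability that the rounded $\phi$ differs from $\phi^*$.

\begin{lemma}\label{lem:pcp}
Given an instance of Post's problem and a sign $\chi$, one can construct in polynomial time a determined program and an integer $M$ such that $\opt_1=0$ and
\[
\opt_{k+1}=3M^k+\chi(2N_k-N^k)\qquad\text{for all }k\ge1 .
\]
\end{lemma}

\begin{proof}
A \emph{cell} is a tile in which a prefix of the top word and a prefix of the bottom word are marked. Let $M$ be the number of cells, and let $\Sigma$ consist of the cells and $\#$. A \emph{configuration} is $\#$ followed by $k\ge1$ cells. It is \emph{initial} if nothing is marked. Its next top symbol is the leftmost unmarked top symbol, if there is one, and likewise for the bottom. Define a successor as follows.
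\begin{itemize}
\item If the number of marks is even and the two next symbols exist and are equal, mark the top one.
\item If the number of marks is odd and the next bottom symbol exists, mark it.
\end{itemize}
A configuration with no successor is \emph{terminal}. It is \emph{good} if everything is marked and the number of marks is even, and \emph{bad} otherwise.

Each step adds one mark and preserves the tiles. So the configurations form trees rooted at the terminal ones, and each tree contains at most one initial configuration. An initial configuration has a good root exactly when its tiles form a solution.

Encode a configuration as a word of singleton labels. Encode a step in the same way, except that the changed position has the label $\{\text{old cell},\text{new cell}\}$. The steps, the good terminals, the bad terminals and the initial configurations form four regular languages. Indeed, a deterministic automaton only has to track the parity of the marks, the two next symbols, and whether the changed cell is the right one.

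Take three disjoint copies of each of the first three automata, with types $0$, $1$ and $-1$ respectively, and one copy of the fourth, with type $\chi$. Enter each copy from state $0$ by reading $\#$.

Set every variable to $+1$ on trees with a good root and to $-1$ on the other trees. Each of the $M^k$ configurations then earns $3$, through its step or as a terminal. The initial configurations earn a further $\chi(2N_k-N^k)$.

Now consider any other sign assignment on a tree. If $\psi$ differs, then either the root is wrong, which loses $6$, or the two ends of some step disagree, which loses $3$. The initial configuration regains at most $2$. If only $\phi$ differs, at least $2$ is lost. So the stated assignment is optimal and the program is determined.
\end{proof}

\subsection{The Source}

Fix a determined program $\cA$, a rational $r\in(0,1)$ and a small rational $\eps>0$. Put
\[
\gamma:=\eps^3,\qquad\delta:=\eps^{30},\qquad\theta:=\gamma\delta .
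\]
In this section and the next, $O(\cdot)$ hides factors at most $C_r(|\Sigma|+Q+|\cT|)^{C}$, with $C$ absolute. They never depend on the protocol or on the number of samples. We take $\eps$ small in terms of finitely many such factors, so $1/\eps$ can be an integer of polynomial size.

Alice's letters $a$ and their probabilities $\mu(a)$ are listed in Table~\ref{tab:source}. There, $\mu_c=1-O(\eps)$ normalizes $\mu$, and $p\in[r/2,1]$ is chosen below. Bob's alphabet is $\{\pm1\}\cup\Sigma\cup\{e_{1},e_{-1}\}$. For both players, $\pm1$ are the \emph{core} letters.

If Alice's letter $a$ is core, Bob receives $z\in\{\pm1\}$ with probability $(1+zd(a))/2$. Otherwise he receives $z$ with probability $(1-\gamma+zd(a))/2$, and a uniform element of $B(a)$ with the remaining probability $\gamma$. This defines $P$.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
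\toprule
Alice's letter $a$ & $\mu(a)$ & $d(a)$ & $B(a)$\\
\midrule
core $z$ & $\mu_c/2$ & $pz$ & \\
blank $\star$ & $\eps$ & $0$ & $\Sigma$\\
move $(q,B,q',\zeta)$, for $(q,B,q')\in\cT$ & $\delta$ & $\eps^2\zeta(\gamma q'-q)$ & $B$\\
end $(q,\zeta,\omega)$, for accepting $q$ & $\delta$ & $\eps^2(\omega j(q)/2-\zeta q)$ & $\{e_\omega\}$\\
\bottomrule
\end{tabular}
\caption{The source $P$. Here $z,\zeta,\omega$ range over $\{\pm1\}$.}
\label{tab:source}
\end{table}

Negating all of $z,\zeta,\omega$, while fixing $\star$ and $\Sigma$, is a symmetry of $P$. We call it the \emph{flip}. For a letter $a$ of either player, let $\hat a=a$ if $a$ is core and $\hat a=0$ otherwise. We extend $\mu$ and $B$ to words by taking products.

\paragraph{Live words and leaves.}
The empty word is \emph{live}, with state $0$. If $\lambda$ is live with state $s(\lambda)$, then $\lambda a$ is live in two cases:
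\begin{itemize}
\item $a=\star$ and $s(\lambda)=0$, with new state $0$;
\item $a=(q,B,q',\zeta)$ and $s(\lambda)=\zeta q$, with new state $\zeta q'$.
\end{itemize}
Otherwise $\lambda a$ is a \emph{leaf}. Thus the live words are $\star^h$ and $\star^h\alpha^\zeta$, where $\alpha^\zeta$ is a run with the sign $\zeta$ attached to every transition.

For live $\lambda$, define the \emph{score} $m(\lambda a):=\eps^2s(\lambda)+d(a)$. If $\lambda a$ is live, then $m(\lambda a)=\gamma\eps^2s(\lambda a)$. By induction, for a live word or leaf $a_1\cdots a_k$,
\begin{equation}\label{eq:telescope}
\sum_{i\le k}\gamma^{i-1}d(a_i)=\gamma^{k-1}m(a_1\cdots a_k).
\end{equation}
A leaf is \emph{matched} if it has the form $\star^h\alpha^\zeta(q,\zeta,\omega)$ with $\alpha$ ending at $q$. Its score is then $\eps^2\omega j(q)/2$. Matched leaves with $j(q)=0$ are \emph{free}, and all other leaves are \emph{firm}. By inspection of the table, every firm leaf has $|m|\ge\eps^2/2$.

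Define numbers $v_s$, for $|s|\le Q$, by the contracting linear system
\begin{equation}\label{eq:v}
v_s=\sum_{a\text{ giving a leaf from }s}\mu(a)\,|\eps^2s+d(a)|\ +\ \gamma\sum_{a\text{ taking }s\text{ to a state }s'}\mu(a)\,v_{s'} .
\end{equation}
The two core letters contribute exactly $\mu_cp$. Hence $v_0=\mu_cp+O(\eps^4)$, and
\begin{equation}\label{eq:vs}
v_s=v_0+\eps^3|s|+O(\eps^4).
\end{equation}
Also, $v_0$ is an affine function of $p$ with rational coefficients. So a rational $p=r+O(\eps)$ makes $v_0$ equal to any prescribed rational with $|v_0-r|\le\eps^{60}$. We assume this bound from now on.

\subsection{The Value of the Source}

We also give the players a second source $W$, which offers a competing protocol. A \emph{rival} is one of the following.
\begin{enumerate}
\item[(R0)] The one-point source.
\item[(R1)] The source $\DSBS_r$.
\item[(R2)] The source on $\{0,\pm2\}^2$ with probabilities $\pi_0(u)\pi_0(u')(1+\sigma uu')$, where $\pi_0(0)=3/4$, $\pi_0(\pm2)=1/8$ and $\sigma=\sin(\pi r/2)$. Here we require $r\le r_0$, where $r_0\le1/10$ is an absolute constant fixed in Section~\ref{sec:maj}.
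\end{enumerate}
In (R2) we have $\rho(W)=\sigma>r$. Its Majority protocol is an ordinary vote with abstentions, and has limiting correlation $\frac2\pi\arcsin\sigma=r$.

\begin{theorem}\label{thm:value}
Let
\[
\Val:=v_0+\frac{4}{1-\eps\gamma}\sum_{k\ge1}\theta^{k+1}\opt_k .
\]
Then $\rho^\star(P)=\Val$ and $\rho(P)\le r+O(\sqrt\eps)$. Moreover, for every rival $W$, every finite protocol $(f,g)$ for $P\otimes W$ with $\Ex f=0$ satisfies $\Ex[fg]<\Val$ or $\Ex[fg]\le r$.
\end{theorem}

We first show how this gives the main results.

\begin{proof}[Proof of Theorems \ref{thm:maj}--\ref{thm:formula}]
Use the program of Lemma~\ref{lem:pcp}, and prescribe the rational number
\[
v_0=r-\frac{4}{1-\eps\gamma}\sum_{k\ge1}\theta^{k+2}(3M^k-\chi N^k).
\]
Then $\Val=r+\chi K_0\sum_kN_k\theta^k$ with $K_0=8\theta^2/(1-\eps\gamma)$. This proves Theorem~\ref{thm:formula}.

Now take $\chi=1$. Then $\Val\ge r$, with equality exactly when there is no solution. By Theorem~\ref{thm:value}, $\rho^\star(P\otimes W)=\Val$ for every rival.

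For (R2), with a fixed rational $r\le r_0$, we have $\rho(P\otimes W)=\sigma$. So Majority is optimal exactly when $\Val=r$, which proves Theorem~\ref{thm:maj}. For (R1), one sample achieves $r$. If $\Val>r$, then no finite protocol achieves $\Val$. This proves Theorem~\ref{thm:dict}.
\end{proof}

\section{Why can the players do no better? (Proof of Theorem \ref{thm:value})}\label{sec:rigid}

We treat the samples $(x_i,y_i)$ of $P$ and the samples $(u_i,u_i')$ of $W$ as separate coordinates. The \emph{bit coordinates} are those of $P$ and, in case (R1), also those of $W$. For the latter we write $\hat x_i=u_i$ and $\hat y_i=u_i'$. The letters $F,F'$ denote $[-1,1]$-valued functions of Alice's data, and $G$ denotes such a function of Bob's data.

\subsection{Useful Lemmata on Near-Dictators}

\begin{lemma}\label{lem:spec}
For mean-zero real functions $\phi,\psi$ of one sample of $P$,
\[
\big|\Ex[\phi\psi]-r\Ex[\phi\hat x]\Ex[\psi\hat y]\big|\le O(\sqrt\eps)\,\|\phi\|_2\|\psi\|_2 .
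\]
In particular, $\rho(P)\le r+O(\sqrt\eps)$.
\end{lemma}

\begin{proof}
Assume both norms are $1$. Given $x$, the letter $y$ is non-core with probability at most $\gamma$. Given a core $y$, the letter $x$ is non-core with probability $O(\eps)$. By Cauchy--Schwarz, these two events contribute $O(\sqrt\eps)$.

On core letters, write $\phi(z)=\phi_0+\phi_1z$ and $\psi(z)=\psi_0+\psi_1z$. The remaining contribution is $\mu_c(\phi_0\psi_0+p\phi_1\psi_1)$. Since $\phi$ has mean zero, $\phi_0=O(\sqrt\eps)$. Also $\phi_1=\Ex[\phi\hat x]+O(\eps)$. The same holds for $\psi$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:local}
There are $\eta,c\in(0,1)$, depending only on $r$, with the following property. Let $U$ and $V$ be $[0,2]$-valued functions of Alice's and Bob's data, with $\Ex U,\Ex V\le\eta$. Then for every bit coordinate $i$,
\[
\Ex[\hat x_i\hat y_iUV]\le(r-c)(\Ex U+\Ex V).
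\]
\end{lemma}

\begin{proof}
Let $\rho:=\max\{r,\rho(W)\}$. Every rival satisfies $\frac{1+r}2\rho<r$; for (R2), use $\sigma\le\pi r/2$ and $r\le1/10$. Let $U_z$ and $V_z$ be the restrictions to $\hat x_i=z$ and $\hat y_i=z$, for $z=\pm1$. By \eqref{eq:ES} and the bounds $U^2\le2U$, $V^2\le2V$,
\[
\Ex[U_zV_z]\le\Ex U_z\Ex V_z+(\rho+O(\sqrt\eps))(\Ex U_z+\Ex V_z).
\]
We have $\sum_z\Ex U_z\le(2+O(\eps))\Ex U\le3\eta$, and likewise for $V$. Dropping the terms with $\hat x_i\hat y_i\le0$ gives
\[
\Ex[\hat x_i\hat y_iUV]\le\frac{1+r+O(\eps)}4\sum_z\Ex[U_zV_z]
\le\Big(\frac{1+r}2(\rho+3\eta)+O(\sqrt\eps)\Big)(\Ex U+\Ex V).
\]
Choose $\eta$ small enough.
\end{proof}

For a pair $(F,G)$, let $a_i:=\Ex[F\hat x_i]$ and $b_i:=\Ex[G\hat y_i]$, where $i$ ranges over the bit coordinates. Both vectors have Euclidean norm at most $1$. Let $\tilde x_i$ be $\hat x_i$ if this is nonzero, and a fresh fair sign otherwise. The $\tilde x_i$ are independent fair signs. Put
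\[
R:=\sum_ia_i\tilde x_i/\|a\|,
\]
or let $R$ be a fresh fair sign if $a=0$. Then $\Ex[FR]=\|a\|$, and so
\begin{equation}\label{eq:R}
\Ex(|R|-1)^2=2-2\Ex|R|\le2(1-\|a\|).
\end{equation}
We say that $(F,G)$ is \emph{aligned at $i$} if $a_i,b_i\ge1-\eta$ or $-a_i,-b_i\ge1-\eta$. The next lemma is a weak form of the theorem of \citet{FKN02}.

\begin{lemma}\label{lem:fkn}
There is $\eta'>0$, depending only on $\eta$, such that $\langle a,b\rangle\ge1-\eta'$ implies alignment at some bit coordinate.
\end{lemma}

\begin{proof}
We have $\|a\|\ge1-\eta'$ and $\|a-b\|^2\le2\eta'$. The moments of $R$ are at most the Gaussian ones. By \eqref{eq:R},
\[
2\Big(1-\sum_ia_i^4/\|a\|^4\Big)=\Ex(R^2-1)^2\le\big\||R|-1\big\|_2\,\big\|(|R|+1)^3\big\|_2\le C\sqrt{\eta'}
\]
for an absolute $C$. So one coordinate carries almost all of $a$, and hence almost all of $b$.
\end{proof}

The next lemma describes what the players can achieve without following a sample of $P$. Part (iii) says that if they come close to $r$ in this way, then a small bias $\nu$ is worth only $O(\nu^2)$ to Alice. By \eqref{eq:vs}, its worth under $P$ is linear in $\nu$.

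\begin{lemma}\label{lem:unaligned}
There is $C\ge1$, depending only on $r$, with the following property. If $(F,G)$ is not aligned at any coordinate of $P$, then there are $\xi\ge0$ and a $\pm1$-valued function $\widetilde G$ of Bob's data such that
\begin{enumerate}
\item[(i)] $\Ex[FG]\le r+C(\Ex F)^2-\xi^2/C$;
\item[(ii)] $\Ex|G-\widetilde G|\le C\xi$;
\item[(iii)] $\Ex[F'(\nu+\widetilde G)]\le r+C(\nu^2+\xi^2)$ for every $F'$ and every real $\nu$.
\end{enumerate}
For (R0), one can take $\xi=1$.
\end{lemma}

\begin{proof}[Proof for (R0) and (R1)]
By \eqref{eq:ES} and Lemma~\ref{lem:spec},
\begin{equation}\label{eq:levelone}
\Ex[FG]\le|\Ex F|+r\langle a,b\rangle+r^2\sqrt{(1-\|a\|^2)(1-\|b\|^2)}+O(\sqrt\eps).
\end{equation}
The square root is at most $1-\langle a,b\rangle$. So if $\langle a,b\rangle<1-\eta'$, then
\[
\Ex[FG]\le r+|\Ex F|-(r-r^2)\eta'/2 .
\]
All three parts then hold with $\xi=1$, $\widetilde G=1$ and a large $C$.

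Otherwise, by Lemma~\ref{lem:fkn}, we are in case (R1) and the pair is aligned at a coordinate $i$ of $W$. By symmetry, assume $a_i>0$. Write $F=u_i(1-U)$ and $G=u_i'(1-V)$. By Lemma~\ref{lem:local},
\[
\Ex[FG]=r-r(\Ex U+\Ex V)+\Ex[u_iu_i'UV]\le r-c\Ex V .
\]
Take $\widetilde G=u_i'$ and $\xi=\sqrt{\Ex V}$. Parts (i) and (ii) follow. For (iii), the left side is at most $\Ex|\nu+ru_i|=\max\{r,|\nu|\}\le r+\nu^2/r$.
\end{proof}

Case (R2) is proved in Section~\ref{sec:maj}.

\subsection{Decomposition of the Correlation}

Fix a protocol $(f,g)$ on $n$ samples and an integer $0\le t\le n$. Let $f_\lambda$ be $f$ with its first coordinates of $P$ fixed to the word $\lambda$, and define $g_\beta$ likewise. For live $\lambda$, let $G_\lambda:=\Ex_{\beta\in B(\lambda)}g_\beta$. For a firm leaf $\ell$, let
\[
\dev(\ell):=\mu(\ell)\,\Ex|f_\ell-\sign m(\ell)| .
\]
Let $\tau$ be the first time at which Alice's word is a leaf or Bob's letter is outside $\Sigma$. Split the event $\tau\le t$ into $\cE_1$, where $y_\tau$ is core, and $\cE_2$, where it is not. On $\cE_2$, Alice's word at time $\tau$ is a leaf $\ell$, because Bob receives $e_\omega$ only when she receives an end letter. Define
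\begin{align*}
X_1&:=\Ex[f\cdot(g-y_\tau);\cE_1],\\
X_2&:=\Ex[(f-\sign m(\ell))\,g;\ \cE_2\text{ and $\ell$ is firm}],\\
\Prog&:=\sum_{\substack{h\ge0,\ k\ge1\\ h+k<t}}(\eps\gamma)^h\theta^{k+1}\sum_{\zeta,\omega}\Ex[\val_k(\phi,\psi)],\\
\Rem&:=\gamma^t\sum_{\text{live }\lambda,\ |\lambda|=t}\mu(\lambda)\Big(\Ex\big[f_\lambda\cdot(\eps^2s(\lambda)+G_\lambda)\big]-v_{s(\lambda)}\Big).
\end{align*}
In $\Prog$, we put $\phi_\alpha=\omega f_{\star^h\alpha^\zeta(q,\zeta,\omega)}$ for a run $\alpha$ of type $0$ ending at $q$, and $\psi_\beta=\omega g_{\beta'\beta e_\omega}$. The expectation is over a uniform $\beta'\in\Sigma^h$ and the remaining samples.

\begin{lemma}\label{lem:decomp}
With the sum running over firm leaves of length at most $t$,
\[
\Ex[fg]=v_0+\Prog+\Rem+X_1+X_2-\sum_\ell\gamma^{|\ell|-1}|m(\ell)|\,\dev(\ell).
\]
\end{lemma}

\begin{proof}
Each letter of a live word sends Bob a letter of $\Sigma$ with probability exactly $\gamma$. So \eqref{eq:telescope} gives $\Ex[y_\tau\mathbf 1_{\cE_1}\mid x]$. It equals $\gamma^{|\ell|-1}m(\ell)$ if $x$ starts with a leaf $\ell$ of length at most $t$. It equals $\gamma^t\eps^2s(\lambda)$ if $x$ starts with a live word $\lambda$ of length $t$. Therefore
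\begin{align*}
\Ex[fg;\cE_1]+\Ex[fg;\tau>t]=X_1&+\sum_\ell\gamma^{|\ell|-1}|m(\ell)|\big(\mu(\ell)-\dev(\ell)\big)\\
&+\gamma^t\sum_\lambda\mu(\lambda)\Ex[f_\lambda\cdot(\eps^2s(\lambda)+G_\lambda)].
\end{align*}
Unrolling \eqref{eq:v} gives
\[
v_0=\sum_\ell\gamma^{|\ell|-1}|m(\ell)|\mu(\ell)+\gamma^t\sum_\lambda\mu(\lambda)v_{s(\lambda)} .
\]
It remains to show that $\Ex[fg;\cE_2]=X_2+\Prog$.

Subtracting $X_2$ replaces $f$ by $\sign m(\ell)$ on the firm leaves. On $\cE_2$, Bob's first $\tau$ letters are non-core. Negate $\zeta$ in each of Alice's first $\tau$ letters, keeping $\omega$ fixed. This preserves their joint probability with Bob's data. It also maps unmatched leaves to unmatched leaves and reverses the sign of their score. So the unmatched leaves cancel.

A matched leaf $\star^h\alpha^\zeta(q,\zeta,\omega)$ with $|\alpha|=k$ occurs together with $\cE_2$ with probability $(\eps\gamma)^h\theta^{k+1}$. Bob's word then starts with $\beta'\beta e_\omega$, where $\beta'$ is uniform in $\Sigma^h$ and $\beta$ is uniform in $B(\alpha)$. Summing over the matched leaves gives $\Prog$.
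\end{proof}

\subsection{Bounds on the Correlation}

\paragraph{Derivation of the lower bound.}
Define the \emph{canonical protocol} $(f^*,g^*)$ on the first $t$ samples of $P$. Alice outputs $\sign m(\ell)$ at a firm leaf $\ell$, and $\omega\phi^*_\alpha$ at a free leaf $\star^h\alpha^\zeta(q,\zeta,\omega)$. Bob waits for his first letter outside $\Sigma$. If it is core, he outputs it. If it is $e_\omega$, he outputs $\omega\psi^*_\beta$, where $\beta$ is the part of the preceding word that starts at its last $\#$. In all other cases the output is $0$.

The flip negates both functions, so they have mean zero. For this protocol, $X_1$, $X_2$ and every $\dev(\ell)$ vanish, and each $\val_k$ equals $\opt_k$. Also $\Rem\to0$ as $t\to\infty$. Lemma~\ref{lem:decomp} gives $\rho^\star(P)\ge\Val$.

\paragraph{Choosing the depth.}
Now let $(f,g)$ be any protocol with $\Ex f=0$. Write $F_k:=f_{\star^k}$ and $G_k:=G_{\star^k}$. For $k=0,1,\dots$, check whether $(F_k,G_k)$ is aligned at some remaining coordinate of $P$. If it is, move that coordinate to position $k+1$, and apply the flip to it if necessary, so that
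\[
\Ex[F_k\hat x_{k+1}]\ge1-\eta,\qquad\Ex[G_k\hat y_{k+1}]\ge1-\eta .
\]
This does not disturb the earlier stages. Let $t\le n$ be the first stage with no such coordinate, and apply Lemma~\ref{lem:unaligned} to $(F_t,G_t)$.

If $t=0$, part (i) gives $\Ex[fg]\le r$. For (R0) it gives $\Ex[fg]\le r-1/C<v_0\le\Val$. So it suffices to prove that $\Ex[fg]<\Val$ when $t\ge1$.

We will use one comparison repeatedly. For $b\in\Sigma$, we have $P(\star,b)=\eps\gamma/|\Sigma|$, while $P(a,b)$ summed over all moves $a$ is at most $2|\cT|\delta\gamma$. A live word consists of blanks followed by moves. Summing a geometric series gives, for every $\beta\in\Sigma^k$,
\begin{equation}\label{eq:compare}
\Pr[x_1\cdots x_k\text{ is live and is not }\star^k,\ \ y_1\cdots y_k=\beta]\le O(\eps^{29})\,(\eps\gamma/|\Sigma|)^k .
\end{equation}

\paragraph{Deviations at firm leaves.}
For $k<t$, abbreviate $\hat x=\hat x_{k+1}$ and $\hat y=\hat y_{k+1}$. Put $U_k:=\hat x^2-\hat xF_k$ and $V_k:=\hat y^2-\hat yG_k$. These take values in $[0,2]$ and have means at most $\eta$. When $y_{k+1}$ is core, $V_k$ is the average of $|g_\beta-\hat y|$ over $\beta\in\Sigma^k$.

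By \eqref{eq:compare}, the part of $X_1$ with $\tau=k+1$ is at most $(\eps\gamma)^k$ times
\begin{align*}
-\Ex[F_k\hat yV_k]+O(\eps^{29})\Ex V_k
&\le-\Ex[\hat x\hat yV_k]+\Ex[\hat x\hat yU_kV_k]+O(\eps)\Ex V_k\\
&\le(r-c)\Ex U_k .
\end{align*}
The first step uses that $F_k=\hat x(1-U_k)$ when $x_{k+1}$ is core, which has probability $1-O(\eps)$ given a core $y_{k+1}$. The second step uses $\Ex[\hat x\hat yV_k]=(r+O(\eps))\Ex V_k$ and Lemma~\ref{lem:local}.

Now $\eps^k\Ex U_k$ is the sum of $\dev(\star^kz)$ over $z=\pm1$, and these leaves have $|m|=p\ge r-c/2$. They do not occur in $X_2$. Every other firm leaf $\ell$ has $|m(\ell)|\ge\eps^2/2$ and contributes at most $\gamma^{|\ell|}\dev(\ell)$ to $X_2$. Hence
\[
X_1+X_2-\sum_\ell\gamma^{|\ell|-1}|m(\ell)|\dev(\ell)\le-\frac{\eps^2}4\gamma^{t-1}\sum_\ell\dev(\ell).
\]
Put $\Gamma:=(\eps\gamma)^t$ and $D:=\eps^{-t}\sum_\ell\dev(\ell)$. Let $\Cost\ge0$ be defined like $\Prog$, with $\opt_k-\val_k$ in place of $\val_k$. Since every $\opt_k$ is nonnegative, Lemma~\ref{lem:decomp} gives
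\begin{equation}\label{eq:master}
\Ex[fg]\le\Val-\Cost-\frac{\Gamma D}{4\eps}+\Rem .
\end{equation}

\paragraph{The live words.}
In $\Rem/\Gamma$, the word $\lambda$ has weight $\mu(\lambda)/\eps^t$. By Lemma~\ref{lem:unaligned}(i), the word $\star^t$ contributes at most $\eps^{60}+C(\Ex F_t)^2-\xi^2/C$.

The other live words have total weight at least $\eps^{29}$, since $t\ge1$. Their total weight is $O(\eps^{29})$ by \eqref{eq:compare}. They have nonzero states, so part (iii) and \eqref{eq:vs} give
\[
\Ex[f_\lambda\cdot(\eps^2s(\lambda)+G_\lambda)]-v_{s(\lambda)}\le-\eps^3/2+C\xi^2+\Ex|G_\lambda-\widetilde G| .
\]
As $\widetilde G$ is $\pm1$-valued, $|g_\beta-\widetilde G|=1-\widetilde Gg_\beta$ is affine in $g_\beta$. By \eqref{eq:compare} and part (ii), the weighted sum of the last terms is therefore at most $O(\eps^{29})\Ex|G_t-\widetilde G|=O(\eps^{29})\xi$. Altogether,
\begin{equation}\label{eq:rem}
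\frac{\Rem}\Gamma\le C(\Ex F_t)^2+\eps^{60}-\frac{\xi^2}C+O(\eps^{29})(\xi+\xi^2)-\frac{\eps^{32}}2
\le C(\Ex F_t)^2-\frac{\eps^{32}}4 .
\end{equation}
If $\Cost>C\Gamma$, we are done by \eqref{eq:master}. So assume $\Cost\le C\Gamma$.

\paragraph{Using that Alice's bit is fair.}
Let $\Free_{h,k}$ be the contribution to $\Ex|f-f^*|$ from the free leaves with $h$ blanks and $k$ moves, where $h+k<t$. Put $J:=4C|\cT|$. Counting runs gives $\Free_{h,k}\le\eps^h(J\delta)^{k+1}$. On the other hand, \eqref{eq:margin} gives
\[
\Cost\ge\gamma^{h+k+1}(2|\cT|)^{-k-1}\Free_{h,k},
\qquad\text{so}\qquad
\Free_{h,k}\le\eps^t\gamma^{t-h}(J/\gamma)^{k+1}.
\]
The geometric mean of the two bounds, with weights $1/3$ and $2/3$, is
\[
\Free_{h,k}\le\eps^t\,\eps^{5(t-h)/3}(J\eps^8)^{k+1}.
\]
Since $t-h\ge k+1\ge2$, these terms sum to $O(\eps^{19})\eps^t$.

Now split $0=\Ex[f-f^*]$ over the firm leaves, the free leaves and the live words of length $t$. This gives $|\Ex F_t|\le D+O(\eps^{19})$. As $|\Ex F_t|\le1$, it follows that $(\Ex F_t)^2\le2D+O(\eps^{38})$. By \eqref{eq:master} and \eqref{eq:rem},
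\[
\frac{\Ex[fg]-\Val}\Gamma\le\Big(2C-\frac1{4\eps}\Big)D+O(\eps^{38})-\frac{\eps^{32}}4<0 .
\]
This proves Theorem~\ref{thm:value}, subject to case (R2) of Lemma~\ref{lem:unaligned}. \qed

\section{The Case of Majority (Proof of Lemma \ref{lem:unaligned} for (R2))}\label{sec:maj}

An invariance principle would leave a small additive error here, and we can afford none. The law $\pi_0$ is chosen so that the error at degree one is negative. For small $\sigma$, it outweighs the errors at higher degrees.

Until the last subsection, all constants are absolute, and $o(\cdot)$ refers to $\sigma\to0$, uniformly in everything else. We work with Alice's function $F$; Bob's is treated identically. Recall $a$ and $R$ from Section~\ref{sec:rigid}.

Let $u_S:=\prod_{i\in S}u_i$ and $\widehat F(S):=\Ex[Fu_S]$. The $u_S$ are orthonormal. Write $\widehat F(\{i\})=Aw_i$, where $A\ge0$ and $w$ is a unit vector. Put
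\[
L:=\sum_iw_iu_i,\qquad\kappa:=\sum_iw_i^4,\qquad e:=F-\sign L,\qquad
\Delta=\Delta(F):=\kappa+\Ex\big[|e|\min\{|L|,1\}\big].
\]
Note that $e=-|e|\sign L$ and $\Delta\le3$. Define
\[
H(F):=\sum_{|S|\ge2}\sigma^{|S|}\widehat F(S)^2,\qquad
\cQ(F):=\sigma A^2+H(F)+r\|a\|^2+\sum_T\sigma^{|T|}\|F^{=T}\|_2^2 .
\]
The last sum is over sets $T$ of size at least $2$ that contain a coordinate of $P$.

\begin{lemma}\label{lem:Q}
For all sufficiently small $\sigma$, we have $\cQ(F)\le r-c\sigma\min\{\Delta,1-\|a\|\}$.
\end{lemma}

This requirement on $\sigma$ fixes the constant $r_0$.

\subsection{Useful Lemmata on Linear Forms}

Since $\sum_i|w_i|^3\le\sqrt\kappa$, Berry--Esseen gives
\begin{equation}\label{eq:anti}
\Pr[|L|\le s]=O(s+\sqrt\kappa).
\end{equation}
The same bound holds, conditionally on the original point, after each coordinate is resampled with probability $1/2$, because the conditional variance is at least $1/2$.

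Let $Y$ be an independent symmetric random variable with $\Ex Y^2=O(\kappa)$, whose characteristic function $\varphi(t)$ vanishes for $|t|\ge c_1/\sqrt\kappa$. Here $c_1$ is a small constant. A rescaling of the density proportional to $(\sin y/y)^4$ will do. Put
\[
\Psi:=\Ex_Y\sign(L+Y)=\frac1\pi\int_{\mathbb R}\varphi(t)\frac{\sin(tL)}t\,dt,\qquad h:=F-\Psi .
\]

\begin{lemma}\label{lem:band}
We have $\Ex|e|=O(\sqrt\Delta)$, and
\[
\Ex\big[|h|(\min\{|L|,1\}+\sqrt\kappa)\big]=O(\Delta),\qquad\sum_T2^{-|T|}\|h^{=T}\|_2^2=O(\Delta).
\]
\end{lemma}

\begin{proof}
For $0<s\le1$, we have $\Ex|e|\le2\Pr[|L|\le s]+\Delta/s$. Taking $s=\min\{1,\sqrt\Delta\}$ gives the first claim.

Next, $|\Psi-\sign L|=\Pr_Y[|Y|>|L|]$. So \eqref{eq:anti} gives $\Ex[|\Psi-\sign L|\,|L|]=O(\kappa)$, and hence $\Ex[|h|\min\{|L|,1\}]=O(\Delta)$. Splitting according to whether $|L|\le\sqrt\kappa$ gives $\sqrt\kappa\,\Ex|h|=O(\Delta)$.

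Finally, let $h'$ and $L'$ be the values of $h$ and $L$ after resampling. The last sum equals $\Ex[hh']$. By exchangeability and $|h|\le2$, this is at most $4\Ex[|h|;\,|L'|\le|L|]$. Now use the conditional form of \eqref{eq:anti} and the second claim.
\end{proof}

If $T$ is empty or contains a coordinate of $P$, then $F^{=T}=h^{=T}$. Therefore
\begin{equation}\label{eq:small}
(\Ex F)^2=O(\Delta),\qquad\|a\|^2\le\sum_{i\text{ of }P}\|F^{=\{i\}}\|_2^2=O(\Delta).
\end{equation}
Likewise, $H(h)$ and the last sum in $\cQ(F)$ are $O(\sigma^2\Delta)$.

For $u\sim\pi_0$, write
\[
\mathsf c(t):=\Ex\cos(tu)=1-\tfrac12\sin^2t,\qquad\mathsf s(t):=\Ex[u\sin(tu)]=\tfrac12\sin2t .
\]
For complex $z$, let $T_z\Psi:=\sum_Sz^{|S|}\widehat\Psi(S)u_S$. Let $\Lambda$ be the part of $T_\sigma\Psi$ of degree at least $2$, and let $K:=\sigma^{-1/3}$.

\begin{lemma}\label{lem:gauss}
Suppose $\kappa\le1/16$. Then $H(\Psi)=r-\frac2\pi\sigma+O(\sigma^2\kappa)$. Moreover, wherever $|L|\le K$,
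\[
|\Lambda|=O(\sigma^{4/3})\big(\min\{|L|,1\}+\sqrt\kappa\big).
\]
\end{lemma}

\begin{proof}
Let $|z|\le1/4$. The integral formula for $\Psi$ gives
\[
\frac d{dz}\sum_Sz^{|S|}\widehat\Psi(S)^2
=\frac1{\pi^2}\sum_i\iint\varphi(s)\varphi(t)\frac{\mathsf s(w_is)\mathsf s(w_it)}{st}\prod_{j\ne i}m_j\ ds\,dt,
\]
where $m_j=\mathsf c(w_js)\mathsf c(w_jt)+z\,\mathsf s(w_js)\mathsf s(w_jt)$.

Put $\varrho^2:=s^2+t^2$ and $q:=\varrho^2/2-zst$, so that $\operatorname{Re}q\ge3\varrho^2/8$. Taylor's theorem gives $|m_j-e^{-w_j^2q}|=O(w_j^4\varrho^4)$. Both terms have modulus at most $\exp(-\frac38w_j^2\varrho^2+O(w_j^4\varrho^4))$; for $|w_j|\varrho\ge1$ this holds because they are bounded. On the support of the integrand, $\kappa\varrho^2\le2c_1^2$. Since $w_i^2\le1/4$ and $c_1$ is small, replacing the factors one at a time gives
\[
\prod_{j\neq i}m_j=e^{-q}+O\big((\kappa\varrho^4+w_i^2\varrho^2)e^{-\varrho^2/8}\big).
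\]
The fraction in the integrand is $w_i^2+O(w_i^4\varrho^2)$, and $\varphi(s)\varphi(t)=1+O(\kappa\varrho^2)$ everywhere. So the derivative equals
\[
\frac1{\pi^2}\iint e^{-q}\,ds\,dt+O(\kappa)=\frac2{\pi\sqrt{1-z^2}}+O(\kappa).
\]
Thus $\sum_Sz^{|S|}\widehat\Psi(S)^2-\frac2\pi\arcsin z=O(\kappa)$ on the disc $|z|\le1/4$. Cauchy's estimates for its coefficients of degree at least $2$ give the first claim.

For the second claim, fix the point $u$, and write $\mathrm i=\sqrt{-1}$. Then
\[
T_z\Psi=\frac1\pi\int\varphi(t)\frac{\Pi(t)-\Pi(-t)}{2\mathrm it}\,dt,\qquad
\Pi(t):=\prod_j\big(\mathsf c(w_jt)+\mathrm izu_j\mathsf s(w_jt)\big).
\]
Put $y=w_jt$ and $M_j:=\exp(-\frac38y^2+C_2|y|^3)$, for a large constant $C_2$. Compare the $j$th factor, multiplied by $e^{-\mathrm izu_jy}$, with $e^{-(1-z^2u_j^2)y^2/2}$. Both have modulus at most $M_j$, and they differ by $O(|y|^3M_j)$. For $|y|\le1$ this is Taylor's theorem, and for $|y|\ge1$ the cubic term makes it immediate. Hence, on the support of $\varphi$,
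\[
\Pi(t)=e^{\mathrm iztL}\Big(e^{-(1-z^2\sum_jw_j^2u_j^2)t^2/2}+O\big(\sqrt\kappa\,|t|^3e^{-t^2/4}\big)\Big).
\]
The Gaussian factor is even in $t$ and has modulus at most $e^{-3t^2/8}$. So $|T_z\Psi|=O(|zL|+\sqrt\kappa)$ on the circle $|z|=1/(4+4|L|)$, where $|zL|\le\min\{|L|,1\}$. Cauchy's estimates now give $|\Lambda|=O(\sigma^2K^2)(\min\{|L|,1\}+\sqrt\kappa)$ for $|L|\le K$.
\end{proof}

\begin{lemma}\label{lem:khin}
For every $c_2\in(0,1)$ there is $c>0$ with the following property. Suppose $|F'|\le1$, $A':=\Ex[F'L]\ge0$, and $a':=\Ex[F'R]$ satisfies $|a'|\le1-c_2$. Then
\[
\tfrac\pi2A'^2+a'^2\le1-c\,(\kappa+\Ex|L|-A').
\]
\end{lemma}

\begin{proof}
Taylor's theorem gives $\mathsf c(y)-e^{-y^2/2}\ge y^4/24-y^6/45$, and $\mathsf c(y)\ge1/2$ always. So $\mathsf c(y)\ge e^{-y^2/2}$ for all $y$, and $\mathsf c(y)\ge e^{-y^2/2}(1+y^4/60)$ for $|y|\le1$.

We use the identity $\Ex|X|=\frac2\pi\int_0^\infty(1-\Ex\cos yX)\,y^{-2}dy$. For an independent standard normal $Z$ and $s^2+t^2=1$, it gives
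\begin{equation}\label{eq:khin}
\sqrt{\pi/2}\ \Ex|sL+tZ|\le1-\Omega(s^4\kappa).
\end{equation}
Let $\alpha:=\sqrt{\pi/2}\,A'$ and $\varrho^2:=\alpha^2+a'^2$. The case $t=0$ of \eqref{eq:khin} gives $1-\alpha^2=\Omega(\kappa+\Ex|L|-A')$. Since $1-\alpha^2=(1-\varrho^2)+a'^2$, it suffices to show that $1-\varrho^2=\Omega(a'^2)$.

This is clear if $\alpha^2\le c_2/2$. Otherwise put $(s,t):=(\alpha,|a'|)/\varrho$, so that $s=\Omega(1)$, and let $X:=sL+t\sqrt{2/\pi}\,R$. As $R$ is symmetric and independent of $L$,
\[
\varrho=s\alpha+t|a'|\le\sqrt{\pi/2}\ \Ex|X| .
\]
Obtain $Z$ from $R$ by multiplying each of its signs by the absolute value of an independent standard normal. Given the signs, $Z-\sqrt{2/\pi}\,R$ has mean $0$, variance $1-2/\pi$ and bounded fourth moment. So its conditional mean absolute value is at least $3c_3$, for some constant $c_3>0$.

Given $L$ and the signs, $\Ex|sL+tZ|-|X|$ is therefore nonnegative, and it is at least $c_3t$ when $|X|\le c_3t$. On the event $|R|\le2$, which has probability at least $3/4$, Berry--Esseen gives $\Pr[|X|\le c_3t\mid R]\ge\Omega(t)-O(\sqrt\kappa)$. Together with \eqref{eq:khin}, this yields
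\[
1-\varrho\ge\Omega(\kappa)+\Omega(t)\max\{0,\ \Omega(t)-O(\sqrt\kappa)\}=\Omega(t^2).
\]
In particular $\varrho\le1$, so $t\ge|a'|$, and the claim follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:Q}}

\paragraph{Derivation when $\|a\|$ is close to $1$.}
We have $\Ex[|R|\,|F-\sign R|]=\Ex|R|-\|a\|\le1-\|a\|$. By \eqref{eq:R}, $\Pr[|R|<1/2]\le8(1-\|a\|)$. So $\Ex|F-\sign R|=O(1-\|a\|)$. Since $R$ is independent of $L$, H\"older's inequality gives
\[
A=\Ex[(F-\sign R)L]=O\big((1-\|a\|)^{3/4}\big).
\]
By Parseval, $\cQ(F)\le r\|a\|^2+\sigma A^2+\sigma^2(1-\|a\|^2)$. As $r\ge2\sigma/\pi$, the lemma follows when $\|a\|\ge1-2c_2$, for a small constant $c_2$.

\paragraph{Derivation when $\|a\|\le1-2c_2$.}
Let $\Tail$ be the event $|L|>K$. By Hoeffding's inequality it has probability at most $2e^{-K^2/8}$. Put
\[
F':=F-e\mathbf 1_{\Tail},\qquad d:=\Ex[|e|;\Tail],
\]
and define $A'$ and $a'$ as in Lemma~\ref{lem:khin}. Then $d\le\Delta$, and
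\[
A'-A=\Ex[|e||L|;\Tail]\ge0,\qquad\big|a'-\|a\|\big|\le\sqrt{2d},\qquad\Delta\le\kappa+(\Ex|L|-A')+d .
\]
We claim that
\begin{equation}\label{eq:claim}
\cQ(F)\le r-\tfrac2\pi\sigma+\sigma A'^2+ra'^2-\sigma d+o(\sigma)\Delta .
\end{equation}
This suffices. Indeed, $|a'|\le1-c_2$ for small $\sigma$, and $(r-\frac2\pi\sigma)a'^2=O(\sigma^3\Delta)$ by \eqref{eq:small}. So Lemma~\ref{lem:khin} turns \eqref{eq:claim} into $\cQ(F)\le r-\Omega(\sigma\Delta)$.

If $\kappa>1/16$, then \eqref{eq:claim} is immediate, because $d=o(1)$ and the terms of degree at least $2$ sum to at most $\sigma^2$. Otherwise, expand
\[
H(F)=H(\Psi)+2\Ex[h\Lambda]+H(h).
\]
On $\Tail$ we have $h=e+O(\kappa)$ by Chebyshev's inequality for $Y$. Also $\|\Lambda\|_2\le\sigma^2$, and $\|a\|^2-a'^2\le2\|a\|\sqrt{2d}=O(\sqrt{d\Delta})$. So Lemmas~\ref{lem:band} and \ref{lem:gauss} give
\[
\cQ(F)\le r-\tfrac2\pi\sigma+\sigma A^2+ra'^2+2\Ex[e\Lambda;\Tail]+O(\sigma\sqrt{d\Delta})+O(\sigma^{4/3}\Delta).
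\]
If $\kappa\ge\sigma^2$, then $\sqrt d=O(e^{-K^2/16})=o(\sigma)\Delta$, and \eqref{eq:claim} follows by Cauchy--Schwarz.

Finally, suppose $\kappa<\sigma^2$. We have $T_\sigma\Psi(u)=\Ex[\Psi(u')\mid u]$. Given $u$, the sum $L(u')$ has mean $\sigma L(u)$ and variance in $[3/4,1]$. By Berry--Esseen, on $\Tail$,
\[
\sign(L)\,T_\sigma\Psi\ge\Omega(\sigma K)-O(\sqrt\kappa)=\Omega(\sigma K).
\]
Write $\Lambda=T_\sigma\Psi-\sigma AL+\sigma\sum_i\widehat h(\{i\})u_i$. The last sum has norm $O(\sqrt\Delta)$ by Lemma~\ref{lem:band}. Hence
\[
\Ex[e\Lambda;\Tail]\le-\Omega(\sigma Kd)+\sigma A(A'-A)+O(\sigma\sqrt{d\Delta}).
\]
Now $A^2+2A(A'-A)\le A'^2$, and $O(\sqrt{d\Delta})-\Omega(Kd)\le-d+O(\Delta/K)$. This proves \eqref{eq:claim}. \qed

\subsection{Completing the Proof of Lemma \ref{lem:unaligned}}

Constants may again depend on $r$, and $\eps$ is small in terms of them. Since $(F,G)$ is not aligned, Lemma~\ref{lem:fkn} gives $\langle a,b\rangle<1-\eta'$.

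Inequality \eqref{eq:levelone} holds for (R2) with the coefficient $r^2$ replaced by $1$. Suppose that $\|a\|^2$ or $\|b\|^2$ is at least $1-(r\eta'/2)^2$. Then $\Ex[FG]\le r+|\Ex F|-r\eta'/4$, and we take $\xi=1$ and $\widetilde G=1$ as before.

Otherwise $1-\|a\|$ and $1-\|b\|$ are bounded below. Since $\rho(P)\le\sigma$, we obtain from \eqref{eq:ES}, Lemma~\ref{lem:spec}, \eqref{eq:small} and Lemma~\ref{lem:Q} that
\begin{align}
\Ex[FG]&\le\Ex F\,\Ex G+\tfrac12\big(\cQ(F)+\cQ(G)\big)+O(\sqrt\eps)\big(\Delta(F)+\Delta(G)\big)\notag\\
&\le\Ex F\,\Ex G+r-c\,\big(\Delta(F)+\Delta(G)\big).\label{eq:final}
\end{align}
Take $\xi:=\sqrt{\Delta(G)}$, and let $\widetilde G$ be the sign of the linear form associated with $G$. Part (i) follows from \eqref{eq:final}, because $|\Ex G|=O(\xi)$. Part (ii) is the first claim of Lemma~\ref{lem:band}.

For (iii), note that $\widetilde G$ depends only on the samples of $W$. So we may average $F'$ over the samples of $P$. The pair $(F',\widetilde G)$ then has $a=b=0$, and \eqref{eq:final} applies to it. By \eqref{eq:anti} and \eqref{eq:small}, $|\Ex\widetilde G|=O(\xi)$ and $|\Ex F'|=O(\sqrt{\Delta(F')})$. Therefore
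\[
\Ex[F'(\nu+\widetilde G)]\le r+O(|\nu|+\xi)\sqrt{\Delta(F')}-c\,\Delta(F')\le r+C(\nu^2+\xi^2).
\]
This completes the proof of Lemma~\ref{lem:unaligned}. \qed

\end{document}
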